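# Infinitely many anisotropic minimal surfaces in every closed three-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the anisotropic version of Yau's conjecture: for every smooth even elliptic integrand, a closed three-manifold contains infinitely many smooth closed embedded anisotropic minimal surfaces. The main step is that every width of the anisotropic volume spectrum is attained by a smooth surface. No genericity, pinching or closeness to area is assumed.

## 1. Introduction

Let $M$ be a closed connected Riemannian $3$-manifold. An *elliptic integrand* is a smooth positive function $\Phi(x,\nu)$ on $TM\setminus 0$, even and $1$-homogeneous in $\nu$, such that $\Psi=D^2_\nu\Phi$ is positive definite on $\nu^\perp$. A surface is *$\Phi$-minimal* if it is critical for $\mathbf\Phi(\Sigma)=\int_\Sigma\Phi(x,\nu)$.

**Theorem 1.** *For every elliptic integrand, $M$ contains infinitely many distinct smooth, closed, connected, embedded $\Phi$-minimal surfaces.*

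**Theorem 2.** *For every elliptic integrand and every $p\ge1$, there are disjoint smooth, closed, connected, embedded $\Phi$-minimal surfaces $\Gamma_i$ and positive integers $m_i$ such that the $p$-width satisfies*
$$\omega_p(M,\Phi)=\sum_i m_i\,\mathbf\Phi(\Gamma_i).$$

### Previous results

For area, Theorem 1 is Yau's conjecture, proved by Song [So] following Marques–Neves [MN]. General integrands have no monotonicity formula [Al], and much less was known.

* De Philippis–De Rosa [DD] constructed one $\Phi$-minimal surface with at most one singular point. De Philippis–De Rosa–Li [DDL] removed that point and treated all dimensions. Jiao–Zou [JZ] added an index bound and generic multiplicity one. These results concern one-parameter sweepouts.
* With several parameters, isolated singular points of infinite density could not be excluded. De Rosa–Halavati–Wang [DHW] removed them when the ellipticity ratio is less than $8$, or under a $C^3$-pinching condition. They note that the construction of [DDL] does not appear to extend to several parameters, and that this obstructs the approach to Yau's conjecture.
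* De Rosa–Halavati [DH] proved an anisotropic Weyl law. They also proved smooth realization of all widths in dimensions $3$ to $6$ for integrands close to area.

Theorem 2 removes these restrictions on the integrand in dimension three. To my knowledge, Theorem 1 was not known even for all integrands near area. We do not treat higher dimensions.

### Method

The key idea of [DDL] is to obtain mass ratio bounds from the min-max construction instead of from monotonicity. There a sweepout is rerouted through solutions of obstacle problems by sweeping across small cells, using the nested sweepouts of [CL].

We show that this surgery works for any number of parameters at a single scale $s$, at cost $O(s^2)$ (§3). It yields a slice that is regular at scale $s$ and almost minimizing up to an error $O(s^2)$ (§4–5). In §6 we extend the mass ratio bound from scale $s$ to all scales, using the separation between neighbouring sheets. Separation functions appear in [BK, DHW], and the logarithmic test function goes back to [FS]. Section 8 follows the strategy of [So], with a different confinement argument.

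## 2. Preliminaries

We normalize $\Phi\le1$ on unit vectors. We write $A$ for the second fundamental form. The anisotropic mean curvature $H$ is defined by $\delta\mathbf\Phi(X)=\int H\,X\cdot\nu$. For a measurable set $E$, let $\mathbf\Phi(E;D)$ be the energy of its reduced boundary in $D$, or $+\infty$ if the perimeter is infinite. Sets carry the metric $d(E,F)=|E\triangle F|$.

**Widths.** A *$p$-complex* is a finite simplicial complex $X$ of dimension $p$ with a free simplicial involution $x\mapsto-x$, whose class $w\in H^1(X/\pm;\mathbb Z_2)$ satisfies $w^p\neq0$. A *$p$-sweepout* of an open set $D$ is a continuous map $x\mapsto E(x)\subset D$ on a $p$-complex, with $E(-x)=D\setminus E(x)$. Put
$$\omega_p(D,\Phi)=\inf_E\sup_x\mathbf\Phi(E(x);D).$$
This is monotone in $D$. For $D=M$ it is positive by the isoperimetric inequality. It agrees with the usual definition by flat-continuous families without concentration of mass; see the end of §3.

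**Gluing.** Let $T$ be open with $\mathcal H^2(\partial T)<\infty$, and put $[E,F]_T=(E\cap T)\cup(F\setminus T)$. Let $D^+$ be the set of points where $D$ does not have density zero. Then
$$\mathbf\Phi([E,F]_T)+\mathbf\Phi([F,E]_T)\le\mathbf\Phi(E)+\mathbf\Phi(F)+2\mathcal H^2\big(\partial T\cap(E\triangle F)^+\big).\tag{1}$$
Indeed, the energies agree off $\partial T$, and on $\partial T\setminus(E\triangle F)^+$ all four sets have the same blow-ups.

**Annuli.** Fix $r_0$ such that normal coordinates on balls of radius $1000r_0$ are $1.01$-bi-Lipschitz. Let $U(x;a,b)=\{a<\operatorname{dist}(x,\cdot)<b\}$, where $a=0$ means the whole ball. Put $\lambda U=U(x;a/\lambda,\lambda b)$. A family of annuli $U_l$ is *admissible* if all radii are at most $r_0$ and the sets $100U_l$ are disjoint. It is *$s$-admissible* if, in addition, all nonzero radii are at least $s$.

**Extraction.** Suppose that for each $j$ certain open sets are called good, and that open subsets of good sets are good. Suppose also that, among any $L$ sufficiently small balls about distinct points, one is good when $j$ is large. Pass to a subsequence along which each ball of a countable basis is eventually good or eventually not good. Then all but fewer than $L$ points have a neighbourhood that is good for all large $j$.

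**Results used.**

* **(R1)** [SSA, Bo, DM] Suppose $\mathbf\Phi(F)\le\mathbf\Phi(G)+\Lambda d(F,G)$ whenever $F\triangle G$ lies in a ball of radius $r$. In dimension three, $\partial F$ is then an embedded $C^{1,1/4}$ surface. For fixed $\Lambda,r$ and smoothly converging integrands, such sets are locally compact, and their boundaries converge locally in $C^{1,1/4}$.
* **(R2)** [Wh, Theorem 2] A properly embedded $\Phi$-minimal surface in a punctured ball, with finite area and $\int|A|^2<\infty$, extends smoothly across the puncture.
* **(R3)** [DD, Remark 2.6 and Theorem 2.8] Two-sided stable $\Phi$-minimal surfaces satisfy $\int|A|^2\varphi^2\le C\int(|\nabla\varphi|^2+\varphi^2)$. Under an area bound they satisfy interior curvature estimates and subconverge smoothly.
* **(R4)** [SW] If the support of a $\Phi$-stationary varifold lies on one side of a connected $\Phi$-minimal surface and touches it, then it contains that surface.
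* **(R5)** [Si; KS, Appendix] An integral $2$-varifold whose ordinary mean curvature is in $L^2$ has density at least $1$ at every point of its support.
* **(R6)** (Gromov, Guth [Gu]) $\omega_p(M,\Phi)\le Cp^{1/3}$, by comparison with area.

In §3–7 we fix $p$ and write $\omega=\omega_p(M,\Phi)$. Constants $C_p$ depend only on $p$. Other constants may depend on $M,\Phi,p$, but never on $s$.

## 3. Surgery with many parameters

**Lemma 3.** *Let $E$ be a $p$-sweepout and let $v>0$ be small. Suppose that for each $x$ there is a set $F$ with $d(F,E(x))\le v$ and $\mathbf\Phi(F)\le c$. Then $\omega\le c+C_pv^{2/3}$.*

*Proof.* Subdivide $X$ so that $E$ oscillates by at most $v$ on each simplex. Choose such a set $F_a$ at each vertex $a$, with $F_{-a}=F_a^c$. For a simplex $\tau$ put
$$I_\tau=\Big\{G:\bigcap_{a\in\tau}F_a\subset G\subset\bigcup_{a\in\tau}F_a\Big\},\qquad D_\tau=\bigcup_{a\in\tau}F_a\setminus\bigcap_{a\in\tau}F_a.$$
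Then $|D_\tau|\le3pv$. Let $F_\tau$ minimize $\mathbf\Phi$ in $I_\tau$.

Put $r=v^{1/3}$, and cover $M$ by balls $B(y_i,r)$ whose doubles have bounded overlap. By the coarea formula there are radii $r_i\in(r,2r)$ with
$$\sum_i\mathcal H^2(\partial B(y_i,r_i)\cap D_\tau^+)\le C_pr^2.$$
Grow these balls one after another, from radius $0$ to radius $r_i$. Their unions form a continuous family $T_t$ from $\emptyset$ to $M$, with $\mathcal H^2(\partial T_t\cap D_\tau^+)\le C_pr^2$.

For $G\in I_\tau$, both $G_t=[F_\tau,G]_{T_t}$ and $[G,F_\tau]_{T_t}$ lie in $I_\tau$. The second has energy at least $\mathbf\Phi(F_\tau)$. So (1) gives
$$\mathbf\Phi(G_t)\le\mathbf\Phi(G)+C_pr^2.$$
Thus $(G,t)\mapsto G_t$ contracts $I_\tau$ to $F_\tau$ and raises energy by at most $C_pr^2$.

We have $I_{\tau'}\subset I_\tau$ for faces $\tau'\subset\tau$. Hence we can extend $a\mapsto F_a$ over successive skeleta by coning, making complementary choices on $\tau$ and $-\tau$. After $p$ steps we have a $p$-sweepout with energy at most $c+C_pr^2$. ∎

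The slices just constructed are Boolean combinations of finitely many fixed sets of finite perimeter and at most $p$ balls. They therefore have no concentration of mass. Conversely, a $p$-sweepout in the usual sense gives one in our sense by restricting to the $p$-skeleton and lifting to sets. Letting $v\to0$ shows that the two definitions of $\omega_p$ agree.

## 4. Selecting a slice

We first record a version of Pitts' combinatorial argument [Pi].

**Lemma 4.** *Given two admissible families of $L$ annuli, at most $C_0L$ pairs $U,U'$, one from each family, satisfy $6U\cap6U'\neq\emptyset$. Here $C_0$ is absolute.*

*Proof.* Write $V=6U=U(x;a,b)$ and $V'=6U'=U(x';a',b')$. Within each family the tenfold enlargements are disjoint. By symmetry it suffices to count intersecting pairs with $b\le b'$.

If $V\subset10V'$, then $V$ determines $V'$. Otherwise $V$ contains a point $y$ with $\operatorname{dist}(y,x')\le a'/10$. Since $V$ also meets $V'$, we get $b>a'/3$.

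In that case $10V$ contains a ball of radius $a'/4$ inside $B(x',2a')$. Centre it at $y$ if $\operatorname{dist}(y,x)\ge a'/3$, and otherwise at any point at distance $a'/3$ from $x$. By volume comparison, each $V'$ admits boundedly many such $V$. ∎

Given $K$ and $s$, call $F$ *improvable in $U$* if there is a continuous path $F^t$, $0\le t\le1$, with
$$F^0=F,\qquad F^t\triangle F\subset U,\qquad\mathbf\Phi(F^t)\le\mathbf\Phi(F),\qquad\mathbf\Phi(F^1)\le\mathbf\Phi(F)-2Ks^2.$$

**Proposition 5.** *There are $K,L$, depending only on $p$, with the following property. Let $s$ be small, and let $E$ be a $p$-sweepout with $\sup\mathbf\Phi(E)\le\omega+s^2$. Then there are a parameter $x$ and a set $F$ such that:*

1. *$\mathbf\Phi(E(x))\ge\omega-Ks^2$, $\ |\mathbf\Phi(F)-\omega|\le Ks^2$, and $d(F,E(x))\le s^3/4$;*
2. *$\mathbf\Phi(F)\le\mathbf\Phi(G)+\frac{8K}s\,d(F,G)$ whenever $d(F,G)\le s^3/2$;*
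3. *every $s$-admissible family of $L$ annuli contains a $U$ such that $F$ is not improvable in $3U$.*

*Proof.* Let $K\ge2$. Call $x$ *low* if some set $F_x$ satisfies $d(F_x,E(x))\le s^3$ and $\mathbf\Phi(F_x)<\omega-Ks^2$. Otherwise call $x$ *high*, and let $F_x$ minimize
$$\mathbf\Phi(F)+\tfrac{8K}s\,d(F,E(x))\quad\text{subject to}\quad d(F,E(x))\le s^3.$$
For high $x$, comparison with $E(x)$ gives $\frac{8K}sd(F_x,E(x))\le(K+1)s^2$. Properties 1 and 2 follow. Suppose that property 3 fails for every high $x$.

*A cover.* Embed $X/\pm$ in $\mathbb R^{2p+1}$. Cover it by small open cubes, each meeting at most $q=3^{2p+1}$ others, which we call its neighbours. The part of $X/\pm$ in each cube lifts to two disjoint sets $\pm O_i$, on which $E$ oscillates by at most $s^3$. Choose even continuous functions $\theta_i:X\to[0,1]$, supported in $\pm O_i$, with $\max_i\theta_i\equiv1$.

Pick $x_i\in O_i$ and put $F_i=F_{x_i}$. If $i,k$ are neighbours, then $F_i$ differs from $F_k$ or from $F_k^c$ by a set $D_{ik}$ of volume at most $4s^3$.

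*Choice of annuli.* Each high $i$ has an $s$-admissible family of $L$ annuli $U$ such that $F_i$ is improvable in every $3U$. Discard two kinds of annuli:

* those with $|D_{ik}\cap6U|>s^3/K$ for some neighbour $k$; there are at most $4qK$ of them;
* those for which $6U$ meets more than $L/4q$ of the sets $6U'$ of some high neighbour; by Lemma 4 there are at most $4q^2C_0$ of them.

Take $L>8qK+8q^2C_0$. More than $L/2$ annuli survive in each family, and the choices of the neighbours exclude at most $L/4$. So we can successively choose surviving annuli $U_i$ with $6U_i\cap6U_k=\emptyset$ for neighbours. Let $F_i^t$ be the corresponding paths, and define a $p$-sweepout by
$$\tilde E(x)=E(x)\,\triangle\bigcup_{i\text{ high}}\big(F_i^{\theta_i(x)}\triangle F_i\big).$$

*A cheap set near $\tilde E(x)$.* Fix $x$, and consider only indices with $\theta_i(x)>0$. After taking complements we may assume $x\in O_i$ for all of them. Choose $k$ with $\theta_k(x)=1$.

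For each high $i$, the coarea formula gives $T_i=\{\operatorname{dist}(\cdot,3U_i)<t_i\}$, with $0<t_i<s/6$, such that
$$\mathcal H^2(\partial T_i\cap(F_i\triangle F_k)^+)\le6s^2/K.$$
The closures $\overline{T_i}\subset6U_i$ are disjoint. Property 2 gives $\mathbf\Phi([F_k,F_i]_{T_i})\ge\mathbf\Phi(F_i)-8s^2$. Hence, by (1),
$$\mathbf\Phi([F_i,F_k]_{T_i})\le\mathbf\Phi(F_k)+20s^2.$$

Let $G$ equal $F_i^{\theta_i(x)}$ in each $T_i$, and $F_k$ elsewhere. Then $d(G,\tilde E(x))\le C_ps^3$, and
$$\mathbf\Phi(G)\le\mathbf\Phi(F_k)+C_ps^2+\sum_{i\text{ high}}\big(\mathbf\Phi(F_i^{\theta_i(x)})-\mathbf\Phi(F_i)\big).$$
Every summand is nonpositive. If $k$ is low, then $\mathbf\Phi(F_k)<\omega-Ks^2$. If $k$ is high, its summand is at most $-2Ks^2$. In both cases $\mathbf\Phi(G)\le\omega-Ks^2+C_ps^2$.

Lemma 3 now gives $\omega\le\omega-Ks^2+C_ps^2$, with $C_p$ independent of $K$. This is false for large $K$. ∎

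## 5. Smoothing the slice

**Proposition 6.** *Let $F$ be as in Proposition 5. There are $\sigma=cs$ and a closed embedded $C^3$ surface $\Sigma=\Sigma_s$ with the following properties.*

*(a) We have $|A|\le1/\sigma$, and $\Sigma\cap B(y,\sigma)$ is a single graph of small slope for each $y\in\Sigma$. With $\xi=D_\nu\Phi(y,\nu)$,*
$$\partial F=\{\exp_y(g(y)\xi(y)):y\in\Sigma\},$$
*where $|g|/\sigma+|\nabla g|$ is small. In particular $\operatorname{area}(\Sigma)\le C$.*

*(b) Call an open set $U$ **good** if $\int_{\Sigma\cap U}|\nabla g|^2\le Cs^2$ and, for all $\varphi\in H^1_0(\Sigma\cap U)$ with $|\varphi|\le1$,*
$$\int|A|^2\varphi^2\le C\Big(1+\int|\nabla\varphi|^2\Big),\tag{S}$$
$$\Big|\int H\varphi\Big|\le Cs\Big(1+\int|\nabla\varphi|^2\Big).\tag{H}$$
*Every $s$-admissible family of $L$ annuli contains a good one.*

*Proof.* **Construction.** Fix a small $\kappa>0$. Apply (R1) after dilating by $1/s$. For $\sigma=c(\kappa)s\le s/100$, the surface $\partial F$ is then a single graph in each ball of radius $100\sigma$ centred on it, with scale-invariant $C^{1,1/4}$ norm at most $\kappa$.

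Mollify $1_F$ at scale $\sigma$, and let $\Sigma_0$ be the $\frac12$-level set. In units of $\sigma$, the curvature of $\Sigma_0$ and its derivatives are $O(\kappa)$. In the same units, $\partial F$ is the normal graph over $\Sigma_0$ of a function $f_0$ with $C^{1,1/4}$ norm $O(\kappa)$.

Let $H[f]$ be the anisotropic mean curvature of the graph of $f$, and solve
$$H[f]+\sigma^{-2}(f-f_0)=0.$$
In units of $\sigma$, the linearization at $0$ is $-\operatorname{div}(\Psi\nabla)+1+O(\kappa)$. By the maximum principle and Schauder estimates, it is uniformly invertible from $C^{3,1/4}$ to $C^{1,1/4}$. The inverse function theorem gives a solution of norm $O(\kappa)$.

Let $\Sigma$ be its graph. Then (a) holds. Since $f_0-f$ and $g$ are comparable and have the same sign,
$$\sigma(1+|A|)+|g|/\sigma+|\nabla g|\le C\kappa,\qquad H=b\,g/\sigma^2,\qquad C^{-1}\le b\le C.\tag{2}$$

**The Lagrangian.** Write the energy of the graph $\exp(u\xi)$ over $\Sigma$ as $\mathcal E(u)=\int_\Sigma\mathcal L(y,u,\nabla u)$. The function $\mathcal L(y,z,\mathbf p)$ depends smoothly on $(y,\nu,z,zA,\mathbf p)$.

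For a constant-coefficient integrand in $\mathbb R^3$ we have $\nabla\xi=\Psi A$. The area vector of the graph is then $\det(I+z\Psi A)\nu$ plus a term linear in $\mathbf p$ and annihilated by $\xi$. So in that case $\mathcal L=\Phi(\nu)\det(I+z\Psi A)+O(|\mathbf p|^2)$. In general, for $|z|/\sigma+|\mathbf p|\le C\kappa$, it follows that
$$\mathcal L_{\mathbf p}(y,0,0)=0,\quad\mathcal L_z(y,0,0)=\Phi H,\quad C^{-1}\le\mathcal L_{\mathbf{pp}}\le C,\quad|\mathcal L_{z\mathbf p}|\le C(1+|A|),$$
$$\mathcal L_{zz}=2\Phi\det(\Psi A)+O(\kappa|A|^2+|A|+1)\le-c|A|^2+C(1+H^2).\tag{3}$$
The last step uses $2\det(\Psi A)=(\operatorname{tr}\Psi A)^2-\operatorname{tr}((\Psi A)^2)$ and $H=\operatorname{tr}\Psi A+O(1)$. The constants in (2) and (3) do not depend on $\kappa$, which we now fix small.

**A variational inequality.** Suppose $F$ is not improvable in $3U$. We show that $U$ is good. Put $\ell=D\mathcal E(g)$. Let $\varphi$ be supported in $\frac52U$, with $|\varphi|\le1$ and $|\nabla\varphi|\le1/\sigma$, and choose its sign so that $\ell(\varphi)\le0$. By (3), for $0\le t\le\kappa\sigma$,
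$$\mathcal E(g+t\varphi)-\mathcal E(g)\le-t|\ell(\varphi)|+t^2\int\big(C|\nabla\varphi|^2+C(1+H^2)\varphi^2-c|A|^2\varphi^2\big).$$
If the right side is negative at $t=\kappa\sigma$, it is nonpositive on the whole interval. Its value at $\kappa\sigma$ must therefore exceed $-2Ks^2$. Thus
$$s^{-1}|\ell(\varphi)|+\int|A|^2\varphi^2\le C\Big(1+\int|\nabla\varphi|^2+\int H^2\varphi^2\Big).\tag{4}$$

**Estimate of $g$.** Put $e=|\nabla g|^2+g^2/\sigma^2$. Let $0\le\chi\le1$ be supported in $\frac52U$, with $\sigma|\nabla\chi|\le C$. By (2) and (3),
$$\ell(\chi^2g)\ge c\int\chi^2e-C\int g^2|\nabla\chi|^2.$$
Inequality (4) for $\varphi=t\chi^2g/\sigma$ gives $\ell(\chi^2g)\le Cs^2/t+Ct\int\chi^2e$. Taking $t$ small and fixed, we get
$$\int\chi^2e\le Cs^2+C\int g^2|\nabla\chi|^2.$$

Take $\chi=\chi_0\exp(-\gamma\operatorname{dist}(\cdot,2U)/\sigma)$, where $\chi_0$ is a standard cutoff between $\frac94U$ and $\frac52U$. For small $\gamma$, the derivative of the exponential is absorbed on the left.

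By (a), a ball of radius $u\ge\sigma$ contains area at most $Cu^3/\sigma$. So the contribution of $\nabla\chi_0$ near each nonzero radius $u$ of $U$ is at most $C\sigma u\,e^{-c\gamma u/\sigma}\le Cs^2$. Therefore
$$\int_{2U}e\le Cs^2,\qquad\int_{2U}H^2\le C.\tag{5}$$

**Conclusion.** By (3),
$$\Big|\ell(\varphi)-\int\Phi H\varphi\Big|\le C\int\sqrt e\,\big(|\nabla\varphi|+(1+|A|)|\varphi|\big).$$
Together with (4) and (5), this proves (S), and (H) with $\Phi H$ in place of $H$, for $\varphi$ supported in $2U$ with $|\nabla\varphi|\le C/\sigma$.

For general $\varphi$ as in (b), apply this to its mollification $\bar\varphi$ along $\Sigma$ at scale $\sigma$. The errors are controlled by $\|\varphi-\bar\varphi\|_2\le C\sigma\|\nabla\varphi\|_2$, by $|A|\le1/\sigma$, and by (5). Finally, (S) allows us to multiply $\varphi$ by any smooth function of $(y,\nu)$. This removes the factor $\Phi$. ∎

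## 6. The mass ratio bound

**Theorem 7.** *If $s_j\to0$ and $\Sigma_j=\Sigma_{s_j}$, then the numbers*
$$\Theta_j=\sup_{x,\ r\le r_0}r^{-2}\operatorname{area}(\Sigma_j\cap B(x,r))$$
*are bounded.*

We work in normal coordinates with the Euclidean metric, absorbing the Riemannian metric into $\Phi$. By the last remark in §5, this changes only the constants in (S) and (H). Both inequalities are invariant under dilations, provided $s$ is dilated too. We write $B^\Sigma$ for intrinsic balls.

### 6.1. Local tools

Call an open set $D\subset\Sigma$ *$\delta$-rough* if some $\varphi\in H^1_0(D)$ with $|\varphi|\le1$ satisfies
$$\int H\varphi>\delta s\Big(1+\int|\nabla\varphi|^2\Big).$$
For $\delta\le1$, apply (H) to $(\delta/C)\sum\varphi_i$. This shows:
$$\text{a good set contains at most }C/\delta^2\text{ disjoint }\delta\text{-rough sets.}\tag{6}$$

Next, let $N_u$ be the intrinsic $u$-neighbourhood of a set of $n$ points. Then
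$$\operatorname{area}(N_u)\le u^2\Big(\pi n+\int_{N_u}|A|^2\Big).\tag{7}$$
To see this, use polar coordinates about each point, following each ray as long as it minimizes distance to the set. The Jacobian satisfies $J''\le|A|^2J$, so $J(t)\le t(1+\int_0^t|A|^2J)$. Integration gives (7).

Call a sequence of graphs $f_j$ over the unit disc *tame* if:

* they are pieces of surfaces $\Sigma_s$, moved rigidly and dilated by factors tending to infinity, and the dilated parameters $s_j$ are bounded;
* $|f_j|\le1$, $|\nabla f_j|\le1$ and $\int|A|^2\le1$;
* they are not $\delta_j$-rough, where $\delta_j\to0$.

Along a subsequence, the integrands converge to a constant-coefficient integrand $\Phi_\infty$. Put $\mathcal G(y,z,\mathbf p)=\Phi_j((y,z),(-\mathbf p,1))$. Testing non-roughness with $\nu_3\varphi$ gives, for $\varphi\in H^1_0$ with $|\varphi|\le1$,
$$\Big|\int\mathcal G_{\mathbf p}(y,f_j,\nabla f_j)\cdot\nabla\varphi+\mathcal G_z(y,f_j,\nabla f_j)\varphi\Big|\le C\delta_js_j\Big(1+\int|\nabla\varphi|^2\Big).\tag{8}$$

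**Lemma 8.** *A tame sequence subconverges in $C^1_{\rm loc}$ to a smooth $\Phi_\infty$-minimal graph.*

*Proof.* Extend $\mathcal G_{\mathbf p}(y,f_j(y),\cdot)$ from $|\mathbf p|\le1$ to a uniformly monotone field $b_j(y,\cdot)$ with bounded derivative and Lipschitz dependence on $y$. Solve
$$\operatorname{div}b_j(y,\nabla v_j)=\mathcal G_z(y,f_j,\nabla f_j),\qquad u_j:=f_j-v_j\in H^1_0.$$
Standard estimates bound $v_j$ in $C^{1,\mu}_{\rm loc}$ for some $\mu>0$.

For an interval $I$ of length $s_j$, use $\varphi=s_j^{-1}\int_0^{u_j}1_I$ in (8). Monotonicity gives
$$\int_{\{u_j\in I\}}|\nabla u_j|^2\le C\delta_js_j^2.$$
Suppose $|\nabla u_j|\ge\gamma$ at a point of a fixed compact set. Since $|\nabla^2f_j|\le C/s_j$, we have $|\nabla u_j|\ge\gamma/2$ on a disc of radius $c(\gamma)s_j$, on which $u_j$ oscillates by less than $s_j$. For large $j$ this contradicts the last estimate.

So $\nabla u_j\to0$ locally uniformly. The limit solves the Euler–Lagrange equation by (8), and is therefore smooth. ∎

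**Lemma 9.** *There are $\varepsilon_0,c_0>0$ with the following property. If $r\le r_0$, and $B^\Sigma(x,r)$ has $\int|A|^2<\varepsilon_0$ and is not $\varepsilon_0$-rough, then it contains a graph of slope at most $1/100$ over the disc of radius $1000c_0r$ about $x$ in $T_x\Sigma$.*

*Proof.* Let $R(y)\ge cs$ be the largest radius of such a graph at $y$. Suppose that $\varepsilon_j\to0$ and $R(x_j)/r_j\to0$. Choose $y_j$ at which $(r_j-\operatorname{dist}_\Sigma(x_j,y))/R(y)$ is at least half its supremum, and dilate so that $R(y_j)=1$.

Then $R\ge1/4$ on intrinsic balls about $y_j$ whose radii tend to infinity. The local graphs are tame. Their $C^1$ limits are flat, because $\int|A|^2\to0$. So the normal is asymptotically constant on $B^\Sigma(y_j,3)$. This contradicts $R(y_j)=1$. ∎

**Lemma 10.** *Let $f_j<f_j^+$ be tame graphs of slope at most $1/10$, contained in the same surface. Suppose that $w_j=f_j^+-f_j$ tends to zero at some points of the half disc. Along a subsequence:*

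1. *both graphs converge to the same graph $S$;*
2. *on the lower graph, $w_j\nu_3/\operatorname{dist}(\cdot,\operatorname{graph}f_j^+)\to1$ locally uniformly;*
3. *the tangential gradients $\nabla\log(w_j\nu_3)$ converge weakly in $L^2_{\rm loc}$ to a field $Z$, and for all compactly supported Lipschitz $\psi\ge0$,*
$$\int_S\langle\Psi Z,\nabla\psi\rangle\ge\int_S\psi\big(\langle\Psi Z,Z\rangle+\operatorname{tr}(A\Psi A)\big).\tag{9}$$

*Proof.* Statement 1 is the strong maximum principle. Statement 2 follows from $C^1$ convergence.

Proposition 6(a) gives $w_j\ge cs_j$. So $\varphi=cs_j\zeta^2/w_j$ is allowed in (8) for a cutoff $\zeta$. Subtract the inequalities for the two graphs and divide by $cs_j$. With $Y_j=\nabla\log w_j$, this gives
$$\int a_jY_j\cdot(\nabla\zeta^2-\zeta^2Y_j)=o(1)\Big(1+\int\zeta^2|Y_j|^2\Big).$$
Here $a_j$ converges locally uniformly to the Hessian $\mathcal G_{\mathbf{pp}}$ along the limit graph. Hence $Y_j$ is bounded in $L^2_{\rm loc}$.

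Let $Y$ be the weak limit of the corresponding tangential gradients. By lower semicontinuity, written intrinsically on $S$,
$$\int_S\nu_3^2\langle\Psi Y,\nabla\psi\rangle\ge\int_S\nu_3^2\,\psi\,\langle\Psi Y,Y\rangle.$$
Replace $\psi$ by $\psi/\nu_3^2$. Translation invariance gives the Jacobi equation $\operatorname{div}(\Psi\nabla\nu_3)+\operatorname{tr}(A\Psi A)\nu_3=0$. Test it with $\psi/\nu_3$ and add. The result is (9) for $Z=Y+\nabla\log\nu_3$. ∎

### 6.2. Blow-ups of high density are stationary for area

Suppose from now on that $\Theta_j\to\infty$. Choose balls $B(x_j,\rho_j)$ with mass ratio at least $\Theta_j/2$. The area bound gives $\rho_j\to0$, and Proposition 6(a) gives $\rho_j/s_j\to\infty$. Use normal coordinates at $x_j$.

**Proposition 11.** *If $\rho_j\le r_j\to0$, then every subsequential limit $W$ of the varifolds $\Theta_j^{-1}|r_j^{-1}\Sigma_j|$ is stationary for area in $\mathbb R^3$.*

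*Proof.* Write $\Sigma_j$ for the dilated surface. We have $\|W\|(B(x,u))\le u^2$ for all $x,u$. By extraction, every point outside a finite set $P$ has a neighbourhood that is good for large $j$.

Fix $X\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ and $\zeta\in C_c^\infty(\mathbb R^3\setminus P)$ with $0\le\zeta\le1$. We work in a fixed compact neighbourhood of $\operatorname{spt}\zeta$ that misses $P$. By (S), $\int|A|^2\le C\Theta_j$ on a slightly larger one. Fix a small $r>0$. The constants $C$ below do not depend on $r$, and $j$ is large depending on $r$.

*Step 1: regular points.* Put $\delta_j=\Theta_j^{-1/4}$. Call $x$ *regular* if $B^\Sigma(x,r)$ has $\int|A|^2<\varepsilon_0$ and is not $\delta_j$-rough. By (6), a maximal intrinsically $2r$-separated set $\mathcal I$ of irregular points has at most $C\Theta_j$ elements. By (7), the irregular points have area at most $C\Theta_jr^2$.

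Put $\varrho=c_0r$. For regular $x$ and $u\le1000\varrho$, let $D(x,u)$ be the graph of Lemma 9 over the disc of radius $u$. Choose a maximal intrinsically $\varrho$-separated set $\{y_i\}$ of regular points in $\operatorname{spt}\zeta$. It has at most $C\Theta_j/\varrho^2$ elements. Write $D_i(u)=D(y_i,u)$.

We use two elementary facts. If $D(x,100\varrho)$ meets $D(x',100\varrho)$, then the latter lies in $D(x,1000\varrho)$. If they are disjoint but $D(x,10\varrho)$ and $D(x',10\varrho)$ come within $2\delta_j$, then they are asymptotically parallel there. Otherwise, by Lemma 8, they would cross.

*Step 2: pairing sheets.* Orient $\Sigma_j$ as a boundary. From each point of $D_i(\varrho)$, follow the ray in direction $\nu(y_i)$ until it first hits $\Sigma_j$ or reaches length $\delta_j$. Exclude the starting point from this segment. Call $i$ *paired* if one of these segments ends at a regular point $y_i^+$.

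We claim that at most $C\Theta_j$ indices are unpaired. First, a point $z$ lies on segments of only boundedly many indices. Suppose it lies on segments of $i$ and $k$, where $\nu(y_i)$ and $\nu(y_k)$ are close. If $D_i(100\varrho)$ and $D_k(100\varrho)$ were disjoint, they would be ordered graphs with $z$ strictly above both. The segment from the lower one would then hit the upper one before reaching $z$. So the two discs meet, which leaves boundedly many choices of $k$.

For an unpaired index, every segment has length $\delta_j$ or ends at an irregular point. Count volume for the first kind and area for the second. This gives
$$\pi\varrho^2\cdot\#\{\text{unpaired indices}\}\le C/\delta_j+C\Theta_jr^2,$$
which proves the claim.

If $i$ is paired, the sheet through $y_i^+$ contains a graph $S_i$ above $D_i(20\varrho)$, and Lemma 10 applies. Put $Z_i=\nabla\log(w_i\nu_3)$, computed in the coordinates of $D_i$.

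Suppose $i,k$ are paired and $D_i(2\varrho)$ meets $D_k(2\varrho)$. Over $D_i(10\varrho)$, the sheets $S_i$ and $S_k$ are equal or strictly ordered. Strict order would contradict the first-hit property of $y_i^+$ or $y_k^+$, so they are equal. By Lemma 10(2), on the overlap $Z_i-Z_k$ is the gradient of a function tending uniformly to zero. Hence
$$Z_i-Z_k\rightharpoonup0\quad\text{in }L^2\text{ on the overlap}.\tag{10}$$

*Step 3: cutoffs.* Let $\chi$ be a logarithmic cutoff in the intrinsic distance to $\mathcal I\cup\{y_i:i\text{ unpaired}\}$. It vanishes up to distance $3r$ and equals $1$ beyond $\sqrt r$. By (7),
$$\int|\nabla\chi|^2\le\frac{C\Theta_j}{|\log r|},\qquad\operatorname{area}\{\chi<1\}\le C\Theta_jr.\tag{11}$$
Put $\varphi=\zeta\chi$.

Let $\beta_i$ be a smooth radial bump, equal to $1$ on $B(y_i,\frac32\varrho)$ and supported in $B(y_i,2\varrho)$. Restrict it to $D_i(2\varrho)$ and extend it by zero to $\Sigma_j$. Put $\chi_i=\beta_i\prod_{k<i}(1-\beta_k)$. Then $\sum\chi_i=1$ near $\operatorname{spt}\varphi$, and only paired indices contribute there. On its own sheet, each $\chi_i$ is the restriction of an ambient function whose $C^2$ norm is bounded in terms of $r$.

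*Step 4: the estimate on one disc.* Let $\lambda\le\Psi\le\lambda^{-1}$, where $\Psi$ belongs to $\Phi_\infty$. We claim that, uniformly over paired $i$,
$$\int\operatorname{div}_\Sigma(\chi_i\varphi^2X)\le\int\chi_i\big(|X|^2+\lambda^{-2}|\nabla\varphi|^2\big)+\lambda^{-1}\int\varphi^2\langle\Psi Z_i,\nabla\chi_i\rangle+o(1).\tag{12}$$

Take any sequence $i=i(j)$ and pass to a limit $S$ by Lemma 10. The functions $\varphi$ are uniformly Lipschitz. Along a subsequence all terms converge, except the one containing $|\nabla\varphi|^2$, which is lower semicontinuous. So it suffices to prove (12) on $S$.

There, the left side is at most $\int\chi_i\varphi^2(|X|^2+|A|^2)$. Inequality (9) with $\psi=\chi_i\varphi^2$, followed by Cauchy–Schwarz, gives
$$\lambda\int\chi_i\varphi^2|A|^2\le\int\varphi^2\langle\Psi Z,\nabla\chi_i\rangle+\int\chi_i\langle\Psi\nabla\varphi,\nabla\varphi\rangle.$$
This proves (12).

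*Step 5: summation.* Since $\sum\nabla\chi_i=0$ on $\operatorname{spt}\varphi$,
$$\sum_i\int\varphi^2\langle\Psi Z_i,\nabla\chi_i\rangle=\sum_{i,k}\int\varphi^2\chi_k\langle\Psi(Z_i-Z_k),\nabla\chi_i\rangle.$$
There are at most $C\Theta_j/\varrho^2$ nonzero terms, and by (10) they tend to zero uniformly. Sum (12) over $i$ and divide by $\Theta_j$. Let $j\to\infty$, and then let $r\to0$ using (11). We obtain
$$\delta W(\zeta^2X)\le\int\big(|X|^2+2\lambda^{-2}|\nabla\zeta|^2\big)\,d\|W\|,$$
where $\delta W$ is the first variation of area.

Because $\|W\|(B(x,u))\le u^2$, logarithmic cutoffs at $P$ and at infinity give $\zeta\to1$ with $\int|\nabla\zeta|^2d\|W\|\to0$. Hence $\delta W(X)\le\int|X|^2d\|W\|$. Replacing $X$ by $\pm tX$ and letting $t\to0$ gives $\delta W=0$. ∎

### 6.3. Proof of Theorem 7

Fix a smooth nondecreasing $\beta$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
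$$Q_j(r)=\int_{\Sigma_j}\big\langle\nabla\beta(|x|/r),\nabla\log|x|\big\rangle\ge0.$$
This quantity is dilation invariant and continuous under varifold convergence. Let $\vec H$ be the ordinary mean curvature vector. As in [Si],
$$\Delta\log|x|=\frac{2|x^\perp|^2}{|x|^4}+\frac{\vec H\cdot x^\perp}{|x|^2}\ge-|A|^2.$$
So for $r<r'$,
$$Q_j(r)\le Q_j(r')+\int_{\{r<|x|<2r'\}}|A|^2.\tag{13}$$

For an area-stationary varifold $W$, the same quantity equals $2\int\beta'(u)\,\|W\|(B_{ru})(ru)^{-2}du$. This is nondecreasing in $r$ by the classical monotonicity formula. Proposition 11 therefore gives
$$Q_j(\rho_j)\ge(1-o(1))\Theta_j,\qquad Q_j(r_j)\le Q_j(r_j')+o(\Theta_j),\tag{14}$$
whenever $\rho_j\le r_j\le r_j'\le r_0$ and $r_j'/r_j$ is bounded. If $r_j$ stays away from zero, the second inequality is trivial because $Q_j(r_j)$ is bounded.

Fix $R\ge1000$, and put $r_1=r_0/2R$. If $U$ is an annulus centred at $x_j$ and $RU$ is good, then (S) and a logarithmic cutoff give
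$$\int_U|A|^2\le\gamma_j:=C(1+\Theta_j/\log R).$$
Start with $a_1=\rho_j$. Let $b_k\in[a_k,r_1]$ be maximal such that $\int_{\{a_k<|x|<b_k\}}|A|^2\le\gamma_j$. Put $a_{k+1}=R^4b_k$, and stop when this exceeds $r_1$.

The annuli $R\,U(x_j;a_k,2b_k)$ are $s_j$-admissible, and those with $b_k<r_1$ are not good. So the process stops after at most $L$ steps.

Apply (13) on each nonempty interval $[a_k,b_k/2]$. Apply (14) on the remaining intervals, which have bounded ratio. Since $Q_j(r_1)$ is bounded,
$$(1-o(1))\Theta_j\le L\gamma_j+o(\Theta_j).$$
This is false when $\log R>2CL$. ∎

## 7. Smooth realization of the widths

The following statement contains Theorem 2.

**Theorem 12.** *Let $s_j\to0$, and let $E_j$ be $p$-sweepouts with $\sup\mathbf\Phi(E_j)\le\omega+s_j^2$. Along a subsequence there are slices $G_j=E_j(x_j)$ with $\mathbf\Phi(G_j)\ge\omega-Ks_j^2$, and a varifold $V=\sum m_i|\Gamma_i|$ as in Theorem 2, such that:*

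1. *$G_j$ converges to a set whose boundary is the union of the $\Gamma_i$ with $m_i$ odd; in particular, one-sided components have even multiplicity;*
2. *$\bigcup\Gamma_i$ is stable in at least one member of every admissible family of $L$ annuli;*
3. *$\int\vartheta\Phi\,dV\le\liminf\int_{\partial^*G_j}\vartheta\Phi$ for every smooth $\vartheta:M\to[0,1]$.*

*Proof.* Take $x_j$, $F_j$ and $\Sigma_j$ from Propositions 5 and 6, and let $V=\lim|\Sigma_j|$. By extraction, every point outside a finite set $P$ has a neighbourhood that is eventually good.

On good sets, $\nabla g_j$ and $g_j|A|$ tend to zero in $L^2_{\rm loc}$. By Theorem 7, no mass concentrates at $P$. Hence $|\partial F_j|\to V$ as well, and $\mathbf\Phi(V)=\omega$.

*Regularity.* Use (S), (6) and another extraction. There is a set $P'$, locally finite in $M\setminus P$, such that Lemma 9 applies at a fixed scale near every point outside $P\cup P'$. Near such a point, $\Sigma_j$ consists of boundedly many Lipschitz graphs that are bounded in $W^{2,2}$. They converge uniformly and in $W^{1,2}$. By (H), the limits are $\Phi$-minimal, hence smooth. They cannot cross, so by the maximum principle they are disjoint or equal.

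The limit has locally finite total curvature in $M\setminus P$. By (R2), it extends smoothly across $P'$.

Suppose the total curvature were infinite near some $x\in P$. Then we could find $L$ annuli $U_l$ centred at $x$, with $\{2U_l\}$ admissible, each carrying arbitrarily large total curvature. But for each large $j$ one of the $2U_l$ is good, and then (S) and Theorem 7 give $\int_{\Sigma_j\cap U_l}|A|^2\le C$. This contradicts lower semicontinuity. So (R2) applies at $P$ too, and $V$ has the stated form.

*Statement 1.* The sets $G_j$, the sets $F_j$ and the sets bounded by $\Sigma_j$ have the same limit. By graphical convergence, its indicator function jumps across $\Gamma_i$ exactly when $m_i$ is odd.

*Statement 2.* Suppose $\bigcup\Gamma_i$ is unstable in $U$. Let $\psi_t$ be the flow of a field supported in $U$ along which $V$ has negative second variation. The functions $t\mapsto\mathbf\Phi(\psi_t(F_j))$ converge in $C^2$, so they are uniformly concave near $0$. In one direction they decrease monotonically by a fixed amount. Thus $F_j$ is improvable in $U$ for large $j$. Now apply Proposition 5(3).

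*Statement 3.* Put $T=\{\vartheta>t\}$, and compare $F_j$ with $[G_j,F_j]_T$ in Proposition 5(2). For almost every $t$,
$$\mathbf\Phi(F_j;T)\le\mathbf\Phi(G_j;T)+2Ks_j^2+\mathcal H^2(\partial T\cap(F_j\triangle G_j)^+).$$
Integrate in $t$ and use the coarea formula. ∎

## 8. Proof of Theorem 1

In this section, "minimal surface" means a connected, closed, embedded $\Phi$-minimal surface. Suppose there are only finitely many.

We use one topological fact.

**(Z)** *Let $h$ be an odd continuous real function on a $(p+1)$-complex, and let $\epsilon>0$. After subdivision, $\{|h|<\epsilon\}$ contains a $p$-complex.*

Indeed, subdivide finely and let $Y$ be the union of the simplices that meet $h^{-1}(0)$. The class $w$ vanishes on the union of the other simplices. Since $w^{p+1}\ne0$, we have $w^p\ne0$ on $Y$, hence on its $p$-skeleton.

### 8.1. The core

A *piece* is a compact connected manifold obtained from $M$ by repeatedly cutting along interior minimal surfaces and keeping one component. Each boundary component $B$ of a piece has a collar foliated by leaves $B_t$, with $B_0=B$, of one of two kinds. With respect to the inward normal, either $H>0$ on all $B_t$ with $t>0$, or $H<0$ on all of them. We call $B$ *contracting* in the first case and *expanding* in the second.

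To construct the collar, let $\phi>0$ be the first eigenfunction of the Jacobi operator. If its eigenvalue is nonzero, use the graphs of $t\phi$. Otherwise the implicit function theorem gives graphs $t\phi+O(t^2)$ with $H=c(t)\phi$. Finiteness forces $c(t)\neq0$ for small $t>0$.

**Lemma 13.** *Let $B$ be an expanding boundary component of a piece $\Omega'$. Suppose no interior two-sided minimal surface is contracting on both sides. Then all other boundary components are contracting, and $\mathbf\Phi(\partial\Omega'\setminus B)<\mathbf\Phi(B)$.*

*Proof.* Minimize $\mathbf\Phi$ among the mod $2$ cycles $B+\partial E$ with $E\subset\Omega'$. Locally this is a perimeter problem with a smooth obstacle, so (R1) applies. By the strong maximum principle, each component of the minimizer is a boundary component or an interior minimal surface.

Interior components lie in $\partial E$, so they are two-sided. No component has an expanding side, since moving it to a nearby leaf would lower the energy. Hence there are no interior components, and the minimizer is $\partial\Omega'\setminus B$. Its energy is less than that of $B$, because $B$ is expanding. ∎

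Consider the pieces all of whose boundary components are contracting; $M$ is one of them. Among these, choose $\Omega$ with the fewest interior minimal surfaces. No interior minimal surface has all its sides contracting, since we could cut along it. So the hypothesis of Lemma 13 holds in every piece cut from $\Omega$. We deduce three facts.

* *Every side of an interior minimal surface is expanding.* A surface with one side of each kind cannot separate $\Omega$, by the choice of $\Omega$. If it did not separate, cutting would give two boundary components of equal energy, one of them expanding. This contradicts Lemma 13.
* *Any two interior minimal surfaces intersect.* Otherwise, cutting along both would give a piece with two expanding boundary components.
* Let $\alpha$ be the largest energy of a component of $\partial\Omega$, with $\alpha=0$ if there is none. For an interior minimal surface put $a(\Gamma)=\mathbf\Phi(\Gamma)$ if it is two-sided, and $a(\Gamma)=2\mathbf\Phi(\Gamma)$ otherwise. *Then $a(\Gamma)>\alpha$*, by cutting along $\Gamma$ and applying Lemma 13.

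Let $\mathcal A$ be the set of nonnegative integer multiples of the finitely many numbers $a(\Gamma)$.

### 8.2. The case $\partial\Omega=\emptyset$

Here we follow [MN]. We have $\Omega=M$, so Theorem 12 gives $\omega_p\in\mathcal A$ for all $p$. By (R6) and counting, $\omega_p=\omega_{p+1}$ for some $p$.

Let $\mathcal T$ be the finite collection of sets bounded by a possibly empty union of minimal surfaces. Choose a continuous function $h$ on sets with $h(E^c)=-h(E)$ and $|h|=1$ on $\mathcal T$. Apply (Z) to almost optimal $(p+1)$-sweepouts. This gives almost optimal $p$-sweepouts contained in $\{|h|<1/2\}$. By Theorem 12(1), some of their slices converge to an element of $\mathcal T$, a contradiction.

### 8.3. Cylindrical widths

Now assume $\alpha>0$. Give the collar coordinates $(y,t)\in\partial\Omega\times[0,t_0]$ in which the leaves are the level sets of $t$ and $\partial_t$ is parallel to $D_\nu\Phi(dt)$. Use a background metric that is a product in these coordinates, and renormalize so that $\Phi\le1$.

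Write the integrand as $\Phi(y,t;\eta,\tau)$ on covectors $\eta+\tau\,dt$, and put $a(y,t)=\Phi(y,t;0,1)$. By construction,
$$\partial_\eta\Phi(y,t;0,1)=0,\qquad\partial_ta(y,0)=0,\qquad\partial_ta>0\ \text{ for }t>0.$$
By convexity and Taylor's formula, unit covectors satisfy
$$\Phi\ge a|\tau|,\qquad\eta\cdot\partial_\eta\Phi\ge c|\eta|^2,\qquad|\partial_t\Phi|\le C(t+|\eta|^2).\tag{15}$$

Attach $\partial\Omega\times(-\infty,0]$ to $\Omega$. Extend $\Phi$ to an integrand $\Phi_*$ that is independent of $t$ for $t\le0$. Let $C_\ell=\Omega\cup(\partial\Omega\times(-\ell,0])$, and put
$$w_p=\lim_{\ell\to\infty}\omega_p(C_\ell,\Phi_*).$$

**Lemma 14.** *We have $w_p\le\alpha p+Cp^{1/3}$ and $w_{p+1}\ge w_p+\alpha$.*

*Proof.* Every $p$-complex has an odd map to $S^p$, since $S^p$ is $(p-1)$-connected. View $S^p$ as the unit sphere of polynomials $q$ of degree at most $p$. Let $f$ map the cylinders of $C_\ell$ to disjoint intervals, affinely in $t$. Use the sets $\{q(f)>0\}$ on the cylinders, and a sweepout from (R6) on $\operatorname{int}\Omega\subset M$. The energy is at most $p\alpha+Cp^{1/3}+\mathbf\Phi(\partial\Omega)$. This proves the first bound.

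For the second, choose a boundary component $B$ with $\mathbf\Phi(B)=\alpha$, and put $D=B\times(-2\ell,-\ell)$. For a set $E$ with sections $E_t\subset B$, put $m(t)=\int_{E_t}a(y,0)\,dy$. By (15) and the isoperimetric inequality on $B$,
$$\mathbf\Phi_*(E;D)\ge\operatorname{Var}(m),\qquad\mathbf\Phi_*(E;D)\ge c\int\min(m,\alpha-m)\,dt.$$
Suppose the mean of $m$ is within $\alpha/10$ of $\alpha/2$, and $\mathbf\Phi_*(E;D)\le\alpha$. The second inequality gives $\operatorname{ess\,inf}m\le C/\ell$ and $\operatorname{ess\,sup}m\ge\alpha-C/\ell$. The first then gives $\mathbf\Phi_*(E;D)\ge\alpha-C/\ell$.

Apply (Z) to the mean of $m-\alpha/2$. It follows that $\omega_{p+1}(C_{2\ell})\ge\omega_p(C_\ell)+\alpha-C/\ell$. ∎

**Proposition 15.** *For every $p$, $w_p\in\mathcal A$.*

*Proof.* **Step 1: closed approximations.** Choose smooth positive functions $h_j$ on $(-\infty,t_0]$ with
$$h_j(t)=t\ \text{ for }t\ge1/j,\qquad0<h_j'\le1,\qquad h_j'\le1/j\ \text{ for }t\le0.$$
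On $C_{j+2}$, define $\Phi_j$ by replacing $\Phi(y,t;\cdot)$ with $\Phi(y,h_j(t);\cdot)$. Then $\Phi_j/\Phi_*\to1$ uniformly. Let $N_j$ be the double of $\overline{C_{j+3}}$, and extend $\Phi_j$ to an elliptic integrand on $N_j$ that is at most $1$.

Let $\vartheta:N_j\to[0,1]$ be smooth, equal to $0$ on $C_j$, equal to $1$ outside $C_{j+1}$, and a monotone function of $t$ in between. Put
$$\Phi_{j,u}=e^{-u\vartheta}\Phi_j,\qquad\omega(u)=\omega_p(N_j,\Phi_{j,u}).$$
A sweepout of $C_{j+2}$ extends to $N_j$ by the sets $\{q(f)>0\}$, now with $f$ a Morse function. Therefore
$$\omega_p(C_j,\Phi_j)\le\omega(u)\le\omega_p(C_{j+2},\Phi_j)+C(j,p)e^{-u}.\tag{16}$$

We use Struwe's monotonicity trick [St]. Put $\gamma=1/((K+1)j)$. The function $\omega(u)$ is bounded and nonincreasing, so there are arbitrarily large $u$ with $\omega'(u)>-\gamma$. Fix one with $C(j,p)e^{-u}<1/j$.

For small $\epsilon>0$, take a sweepout with $\sup\mathbf\Phi_{j,u-\epsilon}\le\omega(u)+\gamma\epsilon$. Apply Theorem 12 to $\Phi_{j,u}$ with $s^2=\gamma\epsilon\to0$. The selected slices $G$ satisfy
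$$\epsilon\int_{\partial^*G}\vartheta\,\Phi_{j,u}\le\mathbf\Phi_{j,u-\epsilon}(G)-\mathbf\Phi_{j,u}(G)\le(K+1)\gamma\epsilon.$$
Together with (16), this gives smooth min-max varifolds $V_j$, with supports $S_j$, such that
$$\mathbf\Phi_{j,u}(V_j)\to w_p,\qquad\int\vartheta\,\Phi_{j,u}\,dV_j\le1/j.\tag{17}$$
In particular the areas of $S_j\cap C_j$ are bounded.

**Step 2: a tilt estimate.** Suppose $f$ is supported in $[-j,t_0]$. Stationarity along $f(t)\partial_t$ reads
$$\int_{S_j}\big(f'\,\eta\cdot\partial_\eta\Phi_j+f\,\partial_t\Phi_j\big)=0.$$
Take $f=j+t$ on $[-j,0]$ and $f=(t+1/j)^{-1}$ on $[0,t_0/2]$, and cut it off on $[t_0/2,t_0]$.

On $[-j,0]$ we have $f'=1$ and $fh_j'\le1$, so this region contributes a bounded amount. On $[0,t_0/2]$ we have $f'=-f^2$ and $fh_j\le1$. Since $|\eta|=|\nabla t|$ on $S_j$, inequality (15) gives
$$\int_{S_j\cap\{0<t<t_0/2\}}\frac{|\nabla t|^2}{(t+1/j)^2}\le C.$$
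Let $\chi_\delta(t)$ be the logarithmic cutoff that vanishes for $t\le\delta^2$ and equals $1$ for $t\ge\delta$. Then
$$\limsup_j\int_{S_j}|\nabla\chi_\delta|^2\le C/|\log\delta|^2.\tag{18}$$

**Step 3: confinement.** The constants $L$ and $r_0$ do not depend on $j$. By Theorem 12(2) and extraction, every point of $\Omega$ outside a finite set $P$ has a ball in which $S_j$ is eventually stable. This includes points of $\partial\Omega$.

Let $V$ be the limit of $|S_j|$ in $\operatorname{int}\Omega$. It has finite mass. By (R3), the convergence is smooth away from $P$. View $V$ as a varifold in a slight enlargement of $\Omega$ carrying the original integrand, with $\|V\|(\partial\Omega)=0$. Multiplying test fields by $\chi_\delta$ and using (18) shows that $V$ is $\Phi$-stationary there.

We claim that $\operatorname{spt}V$ misses $\partial\Omega$. Otherwise, by (R4), it contains a boundary component $B$. Pick $x\in B\setminus P$ and a cutoff $\zeta$ near $x$. Use $\zeta\chi_\delta$ in the stability inequality (R3). By (18), $\int|A|^2dV<\infty$ near $x$.

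Using $\chi_\delta$ once more, the first variation of area of $V$ near $x$ has no singular part on $B$. It is therefore given by an $L^2$ mean curvature. By (R5), $V$ has density at least $1$ at all points of $B$ near $x$. This contradicts $\|V\|(B)=0$ and proves the claim.

Choose $t_1\in(0,t_0)$ such that $\{t=t_1\}$ misses $P\cup\operatorname{spt}V$. By smooth convergence, $S_j$ misses this level for large $j$.

The components of $S_j$ on the inner side of this level are interior minimal surfaces of $\Omega$. By §8.1 there is at most one. By Theorem 12(1), its energy counted with multiplicity belongs to $\mathcal A$.

Any other component misses $\{-j-2<t<t_1\}$. Otherwise, at its maximum of $t$, it would touch a leaf from below. This violates the maximum principle, because $\partial_t\big(e^{-u\vartheta}a(y,h_j(t))\big)>0$. So these components lie in $\{\vartheta=1\}$, and by (17) their total energy is at most $1/j$.

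Since $\mathcal A$ is closed, (17) gives $w_p\in\mathcal A$. ∎

### 8.4. Conclusion

By Lemma 14, $w_p\to\infty$, so $\mathcal A\ne\{0\}$. Let $a_*=\min a(\Gamma)$ and $\gamma=(a_*-\alpha)/4>0$.

By Bohr's recurrence theorem, every interval of some fixed length contains a number $T$ lying within $\gamma$ of $a(\Gamma)\mathbb Z$ for all $\Gamma$ simultaneously. For such $T$, the interval $(T+\gamma,\,T+a_*-\gamma)$ misses $\mathcal A$ and has length $\alpha+2\gamma$. There are at least $cw_p-C$ disjoint such intervals in $[w_1,w_p]$.

Every increment $w_{k+1}-w_k$ is at least $\alpha$. By Proposition 15, each of these intervals lies within a single increment. An increment containing $n$ of them exceeds $\alpha$ by at least $2\gamma n$. Hence
$$w_p\ge\alpha p+2\gamma c\,w_p-C.$$
This contradicts $w_p=\alpha p+O(p^{1/3})$, and Theorem 1 follows. ∎
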